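# Smooth volume-preserving actions of lattices in SL(n,ℝ) on n-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We classify the $C^\infty$ volume-preserving actions of lattices in $SL(n,\mathbb R)$ on closed connected $n$-manifolds. Every such action with infinite image is smoothly conjugate to a Katok–Lewis action, obtained from finitely many copies of $\mathbb T^n$ and $\mathbb T^n/\pm1$ by blowing up finite orbits and gluing. A classification was previously known for real-analytic actions.

## 1. Introduction

Throughout, $n\ge3$ and $m=n-1$. "Smooth" means $C^\infty$, and a volume is a smooth positive density.

Zimmer's program asks for a classification of the volume-preserving actions of higher-rank lattices [Zi]. For a lattice $\Gamma<SL(n,\mathbb R)$, the first dimension in which such an action can have infinite image is $n$. Katok and Lewis [KL] constructed non-algebraic examples in this dimension. Fisher and Melnick [FMe, Conjecture 3.6] conjectured that every action on a closed $n$-manifold is finite, extends to the ambient group, or is built from tori by surgery. We settle the volume-preserving case of this problem.

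### The models

An *affine model* $(Y,F)$ consists of the following data.

- A finite disjoint union $Y$ of copies of $\mathbb T^n$ and $\mathbb T^n/\pm1$.
- An affine $\Gamma$-action on $Y$ in which the stabilizer of each component has unbounded linear part.
- An invariant volume that is a multiple of Haar measure on each component.
- A finite invariant set $F\subset Y$ containing all singular points.

At $z\in F$, take a centred affine coordinate $x$ in which the volume is $dx$. At a singular point, $x$ is defined up to sign. Put $(s,\theta)=(|x|^n,x/|x|)$, and replace $z$ by the boundary $\{s=0\}$, a copy of $S^{n-1}$ or $\mathbb{RP}^{n-1}$. A linear map $A$ becomes
$$(s,\theta)\mapsto\big(s|A\theta|^n,\;A\theta/|A\theta|\big),\tag{1}$$
and $dx=\frac1n\,ds\,d\theta$. This *blow-up* $X$ is therefore a compact manifold with boundary carrying a volume-preserving action.

Let $\tau$ be a fixed-point-free equivariant involution of $\partial X$ which, on each boundary component, is induced by a linear map of determinant $\pm1$. Use these linear maps to identify the affine coordinates at paired boundary points. Give $X/\tau$ the charts that equal $(s,\theta)$ on one side of a seam and $(-s,\theta)$ on the other. Since (1) is linear in $s$, we obtain a real-analytic volume-preserving action on the closed manifold $X/\tau$. We call it a *Katok–Lewis action*. The case $F=\emptyset$ is allowed.

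### Results

**Theorem A.** *Let a lattice $\Gamma<SL(n,\mathbb R)$, $n\ge3$, act on a closed connected $n$-manifold $M$ by smooth volume-preserving diffeomorphisms. Then either the image is finite, or the action is conjugate to a Katok–Lewis action by a smooth volume-preserving diffeomorphism.*

There is no hypothesis of ergodicity, entropy or hyperbolicity, and the conjugacy is equivariant for the whole lattice.

Part of the argument needs no invariant volume.

**Theorem B.** *Let $\Gamma$ act smoothly on a closed $n$-manifold $M$, preserving an ergodic probability measure $\mu$ for which some element has positive entropy. Then there are an affine model $(Y,F)$ and a smooth equivariant open embedding $Y\setminus F\to M$ carrying the volume of $Y$ to $\mu$.*

**Corollary C.** *Suppose that the action in Theorem A has infinite image.*

1. *It is smoothly conjugate to a real-analytic action. The volume has finitely many ergodic components, each open modulo a null set.*
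2. *If $M$ is aspherical, in particular if $M$ is homeomorphic to $\mathbb T^n$, the action is smoothly conjugate to an affine action on $\mathbb T^n$.*
3. *If $n$ is odd and $M$ is orientable, then $M$ is a connected sum of copies of $\mathbb T^n$, $\mathbb{RP}^n$ and $S^1\times S^{n-1}$.*

### Previous results

Brown, Fisher and Hurtado [BFH] proved finiteness of volume-preserving actions in dimension less than $n$. Brown, Rodriguez Hertz and Wang [BRW2] classified all actions in dimension $n-1$.

In dimension $n$, smooth conjugacy theorems were known under uniform hypotheses, such as an Anosov element [BRW1] or a dominated splitting [Le]. Under the hypotheses of Theorem B, Brown and Lee [BL], building on [KR2], obtained a measurable conjugacy to an affine action, with a continuous semiconjugacy on an open set. Lee and Miller [LM] showed that actions with a measurable invariant metric are isometric.

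Katok and Rodriguez Hertz [KR1] treated real-analytic actions on $\mathbb T^n$ with standard homotopy data. Recently Rodriguez Hertz and Wang [RW1] classified all real-analytic actions on closed $n$-manifolds; see also [RW2]. Their main input is a superrigidity theorem for analytic germs.

Theorem A removes analyticity in the volume-preserving case, and Theorem B makes the Brown–Lee conjugacy smooth. We do not classify all smooth actions without an invariant volume.

### Method

We use the idea of [KR1]. A Cartan subgroup supplies a periodic point at which the conjugacy is continuous. Regularity near that point then spreads, because nonempty invariant open subsets of the torus are cofinite.

In [KR1], local regularity comes from the analytic linearization theorem of Cairns and Ghys [CG]. We obtain it instead from a quantitative form of the spreading argument. Every point near the periodic point can be moved within $\varepsilon$ of one of finitely many rational rays, at a cost polynomial in $1/\varepsilon$. It therefore suffices to know the conjugacy to infinite order along those rays, and this reduces to ordinary differential equations. The same method applies at the punctures, where it forces the coordinate $s=|x|^n$.

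## 2. Results used

The action on $M$ is denoted by $\rho$. A *Cartan action* is an action of $\mathbb Z^{n-1}$ on $\mathbb T^n$ by automorphisms, all nontrivial elements being hyperbolic. It is irreducible on every finite-index subgroup. Every finite-index subgroup of $SL(n,\mathbb Z)$ contains such a *Cartan subgroup*, coming from the units of a totally real field.

Besides standard Pesin theory we use the following results. Of these, (LM) and (BL) are quoted from preprints.

**(M)** [Ma, Chapters VII and IX]. An unbounded representation of $\Gamma$ on $\mathbb R^n$ is, on a finite-index subgroup, equivalent to the standard representation or its dual. A homomorphism to a compact Lie group of dimension less than $n^2-1$ has finite image. Also $H^1(\Gamma,V)=0$ for every finite-dimensional real representation $V$.

**(Z)** Zimmer's cocycle superrigidity, in the form of [FMa]. Over an ergodic invariant probability measure, the derivative cocycle is measurably cohomologous to $\pi(\gamma)\kappa(\gamma,x)$. Here $\pi$ is a representation of $SL(n,\mathbb R)$ on $\mathbb R^n$, and $\kappa$ takes values in a compact group centralizing $\pi$.

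**(LM)** [LM, Theorem 1.4]. Let a discrete group with property (T) act smoothly on a closed connected manifold, preserving a Borel probability measure $\mu$ and a $\mu$-measurable Riemannian metric. Then it preserves a smooth Riemannian metric.

**(BL)** [BL, Theorem 1.4]. Under the hypotheses of Theorem B, $\mu$ is absolutely continuous. There are a finite-index subgroup $\Gamma'$ and a $\Gamma'$-invariant normalized restriction $\mu_0$ of $\mu$ such that $(M,\mu_0)$ is measurably $\Gamma'$-isomorphic to $L=\mathbb T^n$ or $\mathbb T^n/\pm1$ with Haar measure. The action on $L$ comes from a representation $\Gamma'\to SL(n,\mathbb Z)$. By (M), after shrinking $\Gamma'$, this representation identifies $\Gamma'$ with a finite-index subgroup of $SL(n,\mathbb Z)$.

**(KR)** [KR2, Theorems 1 and 2]. Let $\mathbb Z^{n-1}$ act smoothly on $M$, preserving a weakly mixing probability measure. Suppose that the Lyapunov exponents are nonzero and in general position, and that some element has positive entropy. Then there are an affine action with Cartan linear part on $L'=\mathbb T^n$ or $\mathbb T^n/\pm1$, a finite set $F'\subset L'$, an invariant open set $O$ of full measure, and a continuous equivariant map $h:O\to L'\setminus F'$ with these properties.

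1. The map $h$ is a measurable isomorphism onto Haar measure. For every element of the action, $h$ is injective on almost every stable manifold.
2. Every point of $L'\setminus F'$ lies in arbitrarily small parallelepipeds $P$ such that $h$ has a continuous inverse over $\partial P$.
3. If $\mathcal R$ is the complement of suitable small open neighbourhoods of the points of $F'$, then $h^{-1}(\mathcal R)$ is homeomorphic to $\mathcal R$. In particular it is compact and connected.

**(EL)** The main theorem of [EL]. Let $\mathbb Z^d$, $d\ge2$, act on a torus by automorphisms without virtually cyclic factors, and let $\nu$ be an ergodic invariant probability measure. After passing to a finite-index subgroup, each ergodic component of $\nu$ is invariant under translation by a closed invariant subgroup $G$, and has zero entropy modulo $G$.

**(Be)** [Be]. A proper closed subset of $\mathbb T^n$ invariant under a Cartan action is finite, and so consists of rational points.

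## 3. A smoothness criterion

In Sections 3 and 4, $\Gamma$ has finite index in $SL(n,\mathbb Z)$, and $\varphi:\mathbb T^n\to M$ is a measurable map satisfying
$$\varphi\circ\gamma=\rho(\gamma)\circ\varphi\quad\text{almost everywhere.}$$
We identify maps that agree almost everywhere. In this section $X$ is either $\mathbb T^n$ or its blow-up at $0$.

We write $O(\varepsilon^\infty)$ for a quantity that is $O(\varepsilon^N)$ for every $N$. A smooth function is *flat* at a point if its Taylor series there is zero. Let $\Sigma\subset X$ be compact, with $\varepsilon$-neighbourhood $N_\varepsilon(\Sigma)$. For a smooth map $\psi$ into $M$ defined near $\Sigma$, we write
$$\varphi\sim\psi\ \text{ along }\Sigma\qquad\text{if}\qquad\int_{N_\varepsilon(\Sigma)}d(\varphi,\psi)=O(\varepsilon^\infty).$$
Two smooth maps related in this way have the same jets on $\Sigma$.

A *segment* in the direction of a primitive vector $v\in\mathbb Z^n$ is the closure in $X$ of $\{tv:0<t\le t_0\}$, for some small $t_0>0$.

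**Lemma 3.1.** *For a smooth $\Gamma$-action on a compact manifold, possibly with boundary, there is $a$ such that $\gamma^{\pm1}$ act with $C^k$ norm at most $C_k\|\gamma\|^{ak}$, for all $k\ge1$.*

*Proof.* By [LMR], $\gamma$ has word length $O(1+\log\|\gamma\|)$. Let $D_k(\ell)$ be the supremum of the $k$th derivatives of words of length at most $\ell$, in a fixed finite atlas. The chain rule gives
$$D_k(\ell+1)\le \lambda D_k(\ell)+C_k\sum_{j\ge2}\ \sum_{k_1+\dots+k_j=k}\ \prod_iD_{k_i}(\ell),$$
where $\lambda\ge1$ is independent of $k$. Induction on $k$ gives $D_k(\ell)\le C_k'(2\lambda)^{k\ell}$. ∎

**Lemma 3.2.** *There is $b$ with the following property. For $x\in\mathbb R^n\setminus0$ and $0<\varepsilon<\frac12$, some $\gamma\in SL(n,\mathbb Z)$ with $\|\gamma\|\le\varepsilon^{-b}$ satisfies*
$$\gamma x=(t,y)\in\mathbb R\times\mathbb R^m,\qquad 0<t\le2|x|,\qquad|y|\le\varepsilon t.$$

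*Proof.* Assume $|x|=1$, and let $\eta$ be a small constant multiple of $\varepsilon$. Minkowski's theorem gives a primitive $v$ within $\eta$ of $\mathbb Rx$, with $|v|\le C\eta^{-m}$. Thus $x=\lambda v+O(\eta/|v|)$ with $|\lambda|\le1$.

The lattice $v^\perp\cap\mathbb Z^n$ has covolume $|v|$ and minimum at least $1$, so it has a basis of vectors of length $O(|v|)$. Reduce an integer solution of $\langle\ell,v\rangle=1$ modulo this lattice. Using $\ell$ and the basis as rows, we obtain $\gamma_1\in SL(n,\mathbb Z)$ with $\gamma_1v=e_1$ and $\|\gamma_1\|=O(|v|)$.

Then $\gamma_1x=(t,y)$ satisfies $|t|\le2$, $|y|\le\varepsilon$, and $|(t,y)|\ge\|\gamma_1^{-1}\|^{-1}\ge\varepsilon^{b_1}$, with $b_1=b_1(n)$. If $|y|\le\varepsilon|t|$, we finish by changing two signs if necessary. Otherwise $|y|\ge\varepsilon^{b_1+1}/2$. Adding to $t$ an integer multiple of the largest coordinate of $y$, with multiplier $O(\varepsilon^{-b_1-1})$, puts $t$ in $[1,2]$. ∎

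**Proposition 3.3.** *Suppose that for every primitive $v$ there is a smooth $\psi_v$ with $\varphi\sim\psi_v$ along a segment in direction $v$. Then $\varphi$ is smooth on $\{|x|<r\}\subset X$ for some $r>0$, including the boundary if $X$ is the blow-up. If all the $\psi_v$ are constant, $\varphi$ is constant there.*

*Proof.* Write $SL(n,\mathbb Z)=\bigcup_jg_j^{-1}\Gamma$, a finite union. Let $\Sigma_j$ and $\psi_j$ be the segment and the map for $g_je_1$. Take $r$ small and enlarge $b$. By Lemma 3.2, for every $x$ with $|x|<r$ and every small $\varepsilon$, there are $\gamma\in\Gamma$ and $j$ with
$$\|\gamma\|\le\varepsilon^{-b},\qquad\gamma x\in N_\varepsilon(\Sigma_j).$$
In the blow-up this holds because $(t^n,y/t)$ are smooth coordinates near a segment in direction $e_1$. For a boundary point, apply Lemma 3.2 to its direction.

Embed $M$ in a Euclidean space. Choose $a$ as in Lemma 3.1 for both $X$ and $M$, and put $\delta=\varepsilon^{4ab+2}$. Then $\gamma B(x,\delta)\subset N_{2\varepsilon}(\Sigma_j)$. On $B(x,\delta)$ the map $\psi=\rho(\gamma)^{-1}\psi_j\gamma$ satisfies
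$$\|\psi\|_{C^k}\le C_k\varepsilon^{-2abk}\le C_k\delta^{-k/2},$$
$$\int_{B(x,\delta)}|\varphi-\psi|\le C\varepsilon^{-ab}\int_{N_{2\varepsilon}(\Sigma_j)}d(\varphi,\psi_j)=O(\delta^\infty).$$
Taylor's theorem now gives, in a chart, a polynomial $P_{x,\delta}$ of degree less than $k$ with
$$\delta^{-n}\int_{B(x,\delta)}|\varphi-P_{x,\delta}|\le C_k\delta^{k/2},\tag{2}$$
uniformly in $x$ and $\delta$.

This is Campanato's criterion for smoothness [Ca]; we recall the argument. By equivalence of norms on polynomials, the polynomials attached to substantially overlapping balls of radius comparable to $\delta$ differ there by $O(\delta^{k/2-l})$ in $C^l$. The same holds for balls in a half-space. Patch the polynomials with partitions of unity at scales $2^{-i}$. The resulting maps converge to $\varphi$ in $L^1_{\rm loc}$, and are locally Cauchy in $C^l$ for $l<k/2$. Since $k$ is arbitrary, $\varphi$ is smooth.

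If the $\psi_j$ are constant, (2) holds with constant polynomials, so $D\varphi=0$. ∎

Conjugating by $SL(n,\mathbb Z)$ reduces any primitive direction to $e_1$, so we state the next results for $e_1$ only. Choose $q\ge1$ such that $\Gamma$ contains the $q$th powers of all elementary matrices. From now on put $(t,y)=(x_1,qx_2,\dots,qx_n)$. Then $\Gamma$ contains
$$u_i(t,y)=(t+y_i,y)\quad(1\le i\le m),\qquad (t,y)\mapsto(t,Ay)\quad(A\in\Lambda),$$
where $\Lambda$ has finite index in $SL(m,\mathbb Z)$.

**Lemma 3.4.** *Let $\Sigma$ be a segment in direction $e_1$, with outer endpoint $t_0e_1$. Let $\psi$ be smooth near $\Sigma$, and suppose that $\psi u_i$ and $\rho(u_i)\psi$ have the same jets on $\Sigma$ for all $i$. Assume one of the following:*

*(a) $X=\mathbb T^n$ and $\varphi\sim\psi$ at $0$;*

*(b) $\varphi\sim\psi$ at $t_0e_1$.*

*Then $\varphi\sim\psi$ along $\Sigma$.*

*Proof.* Fix $N$. The points of $N_\varepsilon(\Sigma)$ with $|y|<\varepsilon^N$ have total volume $O(\varepsilon^N)$.

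For any other point $x$ of $N_\varepsilon(\Sigma)$, choose $i$ with $|y_i|$ maximal. For some $|k|\le C\varepsilon^{-N}$, the point $u_i^kx$ is within $C\varepsilon$ of the endpoint named in (a) or (b), and the intermediate iterates stay in $N_{C\varepsilon}(\Sigma)$. In the blow-up this is true because we only need to increase $t$, which decreases $|y/t|$.

At each step the error in the equivariance of $\psi$ is $O(\varepsilon^\infty)$. Telescoping and Lemma 3.1 give
$$d(\varphi(x),\psi(x))\le C\varepsilon^{-aN}d\big(\varphi(u_i^kx),\psi(u_i^kx)\big)+O(\varepsilon^\infty).$$
Integrate, and sum over the $O(\varepsilon^{-N})$ pairs $(i,k)$. These points contribute $O(\varepsilon^\infty)$. So the whole integral is $O(\varepsilon^N)$, for every $N$. ∎

## 4. Smoothness at a fixed point

**Proposition 4.1.** *Suppose that $\varphi$ is not constant and has an essential limit $p$ at $0$, so that $p$ is fixed by $\Gamma$. Suppose that $p$ is a hyperbolic fixed point of some $\rho(\gamma)$. Then $\varphi\sim\psi$ at $0$ for some local diffeomorphism $\psi$.*

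*Proof.* By (M), after shrinking $\Gamma$, the derivative representation $\pi$ at $p$ is standard or dual. The vanishing of $H^1$ removes the nonlinear Taylor terms of the action degree by degree, as in [CG]. Borel's lemma then gives a chart $\chi$ centred at $p$ in which
$$\chi^{-1}\rho(\gamma)\chi(v)=\pi(\gamma)v+O(|v|^\infty)$$
for each $\gamma$. Put $\sigma=\chi^{-1}\varphi$. After discarding a null set, $\sigma(x)\to0$ as $x\to0$.

Fix a hyperbolic matrix $\gamma\in\Gamma$. For small $x$, the iterates $\gamma^jx$ stay near $0$ for $|j|\le c\log(1/|x|)$. The corresponding iterates of $\varphi(x)$ stay near the hyperbolic fixed point $p$. Hence $|\sigma(x)|\le C|x|^\kappa$ for some $\kappa>0$. Consequently, for each fixed $\gamma\in\Gamma$,
$$\sigma(\gamma x)=\pi(\gamma)\sigma(x)+O(|x|^\infty).\tag{3}$$

*The standard case.* Parametrize the hyperplane $x_n=a\ne0$ by $x=(qa\xi,a)$, where $\xi\in\mathbb R^m$. The group $\Gamma$ contains elements acting on it by $\xi\mapsto A\xi+k$, for all $k\in\mathbb Z^m$ and all $A$ in a finite-index subgroup $\Lambda'<SL(m,\mathbb Z)$. Write $\sigma=(\sigma',\sigma_n)$, and put
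$$b(\xi)=\sigma_n(x),\qquad e(\xi)=\sigma'(x)-q\,b(\xi)\,\xi .$$
For fixed $A$ and $k$, and for $\xi$ in a bounded set, (3) gives
$$b(A\xi+k)=b(\xi)+O(|a|^\infty),\qquad e(A\xi+k)=Ae(\xi)+O(|a|^\infty).\tag{4}$$

Restrict $b$ and $e$ to $[0,1)^m$ and regard them as bounded functions on $\mathbb T^m$. For a given $A$, only finitely many $k$ are needed to return to this cube. Take $A$ hyperbolic and compare the sup norms of the stable and unstable components of the two sides of (4). This gives $\|e\|_\infty=O(|a|^\infty)$.

The group $\Lambda'$ has a spectral gap on $L^2_0(\mathbb T^m)$. For $m\ge3$ this follows from property (T). For $m=2$ it holds because $\Lambda'$ is nonamenable and acts on $\mathbb Z^2\setminus0$ with amenable stabilizers. So $b$ is within $O(|a|^\infty)$ in $L^2$ of its mean, which we write as $a\,c_n(a)$.

By (4), both estimates extend to any fixed bounded set of $\xi$. The same argument applies to every coordinate. We obtain functions $c_i$ with
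$$\int_{|x|_\infty\le4r,\ |x_i|\ge r}|\sigma(x)-c_i(x_i)x|\,dx=O(r^\infty).$$
Let $J=\{a:r\le|a|\le4r\}$. Comparing these estimates on $J^n$ gives
$$\iint_{J\times J}|c_i(a)-c_j(a')|\,da\,da'=O(r^\infty)\qquad(i\ne j).$$
Thus all the $c_i$ are within $O(r^\infty)$ in $L^1(J)$ of one constant $c(r)$. Comparing overlapping intervals gives $c(r)-c(r/2)=O(r^\infty)$. So $c(r)=c+O(r^\infty)$ for dyadic $r$ and some constant $c$. Summing over dyadic shells shows that $\varphi\sim\chi(c\,\cdot)$ at $0$.

*The dual case.* Now $\sigma'$ itself satisfies the second relation in (4), with $A^{-T}$ on the right. Hence $\sigma_j=O(|x|^\infty)$ on every cone $\{|x|\le R|x_i|\}$ with $i\ne j$. One of finitely many elementary matrices in $\Gamma$ moves any $x$ into two such cones with different $i$, for a fixed $R$. By (3), $\sigma=O(|x|^\infty)$. So the same conclusion holds, with $c=0$.

Finally, suppose that $c=0$. The constant map $p$ then satisfies Lemma 3.4(a) in every primitive direction. By Proposition 3.3, $\varphi=p$ near $0$. By ergodicity, $\varphi=p$ almost everywhere, a contradiction. Thus $c\ne0$. ∎

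The next lemma extends a formal linearization from a point to a curve. It uses $m\ge2$.

**Lemma 4.2.** *Let $f_1,\dots,f_m$ be commuting germs of diffeomorphisms of $(\mathbb R\times\mathbb R^m,0)$, with $f_i-u_i$ flat at $0$. Then there is a germ $H$, with $H-\mathrm{id}$ flat at $0$, such that each $Hf_iH^{-1}-u_i$ is flat at every point $(t,0)$ near $0$.*

*Proof.* The operators $\Delta_iG=G\circ f_i-G$ commute. Replace the coordinate $y_i$ by $\Delta_it$, which differs from it by a function flat at $0$. Then
$$f_i(t,y)=(t+y_i,\;y+b_i),\qquad b_i=(b_{ij})_j,\qquad b_{ij}=\Delta_i\Delta_jt.$$
The $b_{ij}$ are flat at $0$, and
$$\Delta_kb_{ij}\ \text{ is symmetric in }i,j,k.\tag{5}$$

For a symmetric matrix $\beta$ of homogeneous polynomials of degree $d$ in $y$, put
$$K\beta=(y_k\beta_{ij}-y_i\beta_{kj})_{i,j,k}.$$
If $K\beta=0$, then $\beta_{ij}=y_ih_j$ for some polynomials $h_j$, because $m\ge2$. Symmetry then gives $\beta_{ij}=y_iy_jg$ for a polynomial $g$. In particular, $K$ is injective for $d=0,1$.

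*Step 1: $b=O(|y|^2)$ near $0$.* Let $b^d$ be the part of degree $d$ in the Taylor expansion of $b$ in $y$. Let $v(t)$ be the vector of coefficients of $b^0$ and $b^1$. Work in the local ring of smooth germs in $t$ at $0$, with maximal ideal $\mathfrak m$. Let $I$ be the ideal generated by the entries of $v$, and $I'$ the ideal generated by those of $v$ and $v'$.

Write
$$\Delta_kb_{ij}=\big[b_{ij}(t+y_k,y)-b_{ij}(t,y)\big]+\sum_lb_{kl}\,c_{ijkl},$$
where
$$c_{ijkl}=\int_0^1(\partial_{y_l}b_{ij})(t+y_k,\,y+\lambda b_k)\,d\lambda .$$
All Taylor coefficients in $y$ of $b$ and $c$ lie in $\mathfrak m$, and $c(t,0)\in I$. Therefore the coefficients of degree at most $2$ in the sum lie in $\mathfrak mI$. The bracket has parts of degrees $1$ and $2$ equal to
$$y_k\partial_tb^0_{ij}\qquad\text{and}\qquad y_k\partial_tb^1_{ij}+\tfrac12y_k^2\partial_t^2b^0_{ij}.$$

By (5) and the injectivity of $K$, the entries of $\partial_tb^0$ lie in $\mathfrak mI$. Differentiating, those of $\partial_t^2b^0$ lie in $I+\mathfrak mI'$. The degree $2$ part of (5) now puts the coefficients of $\partial_tb^1$ in $I+\mathfrak mI'$.

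Thus $I'=I+\mathfrak mI'$, and Nakayama's lemma gives $I'=I$. Hence $v'=B(t)v$ for a smooth matrix $B$. Since $v(0)=0$, we have $v=0$ near $0$.

*Step 2: the quadratic term.* Put $\beta=b^2$. The degree $3$ part of (5) says that
$$y_k\partial_t\beta_{ij}+\sum_l\beta_{kl}\,\partial_{y_l}\beta_{ij}$$
is symmetric. Write $\beta_{ij}=g(t)y_iy_j+\eta_{ij}$, with $\eta$ in a fixed complement of $\ker K$. When $\eta=0$, the sum equals $2g^2y_iy_jy_k$, which is symmetric. It follows that $\partial_t\eta=B_1(t)\eta$ for a smooth matrix $B_1$. Since $\eta$ vanishes at $t=0$, it vanishes identically.

Solve $T''+gT'=0$ with $T(0)=0$ and $T'(0)=1$. Then $T-t$ is flat at $0$, and
$$\Delta_i\Delta_jT=(T''+gT')\,y_iy_j+O(|y|^3)=O(|y|^3).$$
Taking $(T,\Delta_1T,\dots,\Delta_mT)$ as new coordinates, we may assume $b=O(|y|^3)$.

*Step 3: higher terms.* Fix these coordinates and a small interval of values of $t$. If $G=O(|y|^e)$, then
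$$\Delta_kG=y_k\partial_tG+O(|y|^{e+2}).$$
Start with $T_3=t$. Suppose that $T_d-t$ is flat at $0$ and that $\Delta_i\Delta_jT_d=O(|y|^d)$, with degree $d$ part $\beta_{ij}$. The coefficients of $\beta$ are flat at $t=0$. Symmetry of $\Delta_k\Delta_i\Delta_jT_d$ gives $K\partial_t\beta=0$, and hence $K\beta=0$. So $\beta_{ij}=y_iy_jg(t,y)$, where $g$ has degree $d-2$ in $y$.

Let $G$ be obtained by integrating $g$ twice in $t$ from $0$. Then $T_{d+1}=T_d-G$ satisfies the inductive hypothesis for $d+1$, on the same interval.

By Borel's lemma, some smooth $T$ has the limiting Taylor series along $y=0$. Then $T-t$ is flat at $0$, and every $\Delta_i\Delta_jT$ is flat along $y=0$. The map $H=(T,\Delta_1T,\dots,\Delta_mT)$ has the required properties. ∎

**Proposition 4.3.** *If $\varphi\sim\psi$ at $0\in\mathbb T^n$ for a local diffeomorphism $\psi$, then $\varphi$ is a smooth local diffeomorphism near $0$.*

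*Proof.* Equivariance of $\varphi$ implies that $\psi\gamma$ and $\rho(\gamma)\psi$ have the same jet at $0$. Apply Lemma 4.2 to $f_i=\psi^{-1}\rho(u_i)\psi$. The map $\psi H^{-1}$ satisfies Lemma 3.4(a) on a short segment. The same argument works in every primitive direction. By Proposition 3.3, $\varphi$ is smooth near $0$, and its jet at $0$ is that of $\psi$. ∎

## 5. Proof of Theorem B

Apply (BL). We may take $\Gamma'$ normal in $\Gamma$, and we identify it with a finite-index subgroup of $SL(n,\mathbb Z)$. Let $\varphi:\mathbb T^n\to L\to M$ be the resulting measurable equivariant map. It carries Haar measure to $\mu_0$.

Choose a Cartan subgroup $C<\Gamma'$. It is weakly mixing for $\mu_0$, and its nontrivial elements have positive entropy. By (Z) and Ruelle's inequality, its exponents are those of the standard representation or its dual. So (KR) applies and gives $h:O\to L'\setminus F'$. We replace $C$ by finite-index subgroups when needed.

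### Step 1: comparing the two models

Put $\vartheta=h\circ\varphi$. We claim that if $w\in L'$ is periodic under a nontrivial element of $C$, then $\vartheta$ has essential limit $w$ at some rational point.

After shrinking $C$ and choosing an origin, the action on $L'$ lifts to a Cartan action by automorphisms of $\mathbb T^n$. Let $\nu$ be the law of $(x,x')\in\mathbb T^n\times\mathbb T^n$, where $x$ is Haar distributed and $x'$ is a uniformly chosen lift of $\vartheta(x)$. This invariant measure is an extension of Haar measure with at most two points per fibre. It therefore has at most two ergodic components under any finite-index subgroup, and each has Haar marginals.

The product action has no virtually cyclic factor, since both factors are irreducible and faithful. So (EL) gives a component $\nu_1$ and a closed subgroup $G$.

Both projections of $G$ are onto. Otherwise the quotient by $G$ would have a toral factor of positive entropy. The first projection has finite kernel, because the fibres of $\nu_1$ are finite. Hence $G^\circ$ is an $n$-torus finitely covering both factors.

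Zero-entropy systems are disjoint from K-systems, so the class of $(x,x')$ modulo $G$ is independent of $x$. Given $x$, this class takes at most two values. Thus $\nu_1$ is carried by finitely many cosets of $G^\circ$, and is a multiple of Haar measure on each.

Let $S$ be such a coset of positive measure. It is invariant under a finite-index subgroup, it finitely covers both factors, and $x'$ lifts $\vartheta(x)$ for almost every $(x,x')\in S$. Choose $(z,z')\in S$ with $z'$ lifting $w$. This point is periodic, so $z$ is rational. A local section of the first projection shows that $\vartheta$ has essential limit $w$ at $z$.

### Step 2: a periodic point with trivial fibre

Let $Z=h^{-1}(\mathcal R)$. We first check that the fibres of $h$ over $\operatorname{int}\mathcal R$ are connected. For a small parallelepiped $P$ as in (KR), the boundary of $h^{-1}(P)$ in the continuum $Z$ lies in the connected set $h^{-1}(\partial P)$. So $h^{-1}(P)$ is connected. Each fibre is either a point or a nested intersection of such continua.

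Let $f=\rho(\gamma)$ with $\gamma\in C$ nontrivial. Choose a $\mu_0$-typical point $x$ with $h(x)\in\operatorname{int}\mathcal R$. Katok's closing lemma [Ka], applied in a Pesin block, gives hyperbolic periodic points $p_j\to x$ with uniform local invariant manifolds. That is, there are $r>0$, $C_0$ and $\lambda<1$, and closed discs $D_j^s\subset W^s(p_j)$ around $p_j$ whose boundaries are at distance $r$ from $p_j$, such that
$$d(f^ky,f^kp_j)\le C_0\lambda^k\qquad(y\in D^s_j,\ k\ge0).\tag{6}$$
There are corresponding discs $D^u_j$ for $f^{-1}$.

For large $j$, the fibre $K_j=h^{-1}(h(p_j))$ is a continuum. It is invariant under a power $g$ of $f$ that fixes $p_j$. We show that if $K_j\ne\{p_j\}$, then $K_j$ meets $\partial D_j^s\cup\partial D_j^u$. The argument is of the kind used in [Mn].

Take a small closed neighbourhood $V$ of $p_j$ such that a point whose forward or backward $g$-orbit stays in $V$ lies in $D^s_j$ or $D^u_j$ respectively. The set $K_j$ contains arbitrarily small nontrivial continua $E\ni p_j$. If one of them stays in $V$ for all forward times, it lies in $D^s_j$.

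Otherwise, let $k(E)$ be the first time at which $g^kE\not\subset V$. As $E$ shrinks, $k(E)\to\infty$. A Hausdorff limit of the sets $g^{k(E)-1}E$ is a nontrivial continuum in $K_j$, containing $p_j$, whose backward orbit stays in $V$. It lies in $D^u_j$.

In either case, iterate the continuum in the expanding direction. It remains in $K_j$, contains $p_j$, and eventually leaves the disc. So it meets the boundary of the disc.

Suppose that $K_j\ne\{p_j\}$ for infinitely many $j$. Passing to a limit, we find $y\in Z$ with $d(x,y)=r$ and $h(y)=h(x)$. By (6) or its backward version, $y\in W^s(x)\cup W^u(x)$. This contradicts (KR)(1).

We have found a hyperbolic periodic point $p$ with $h^{-1}(h(p))=\{p\}$ and $h(p)\in\operatorname{int}\mathcal R$. Since $Z$ is compact, the preimages of small neighbourhoods of $h(p)$ shrink to $p$. By Step 1, $\varphi$ has essential limit $p$ at a rational point $z$.

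### Step 3: spreading smoothness

Apply Propositions 4.1 and 4.3 to $\varphi(z+\cdot)$ and the stabilizer of $z$. They show that $\varphi$ is a smooth local diffeomorphism near $z$.

The set of all points near which $\varphi$ is a smooth local diffeomorphism is thus nonempty, open and $\Gamma'$-invariant. By (Be), its complement $\widetilde F$ is a finite set of rational points. If $L=\mathbb T^n/\pm1$, then $\varphi$ is even, so $\widetilde F$ is symmetric and contains the $2$-torsion points.

Let $F_0$ be the image of $\widetilde F$ in $L$. A local diffeomorphism that is injective almost everywhere is injective. So $\varphi$ induces a diffeomorphism from $L\setminus F_0$ onto an open set $U_0\subset M$.

### Step 4: the whole lattice

The flat connection is the only smooth $\Gamma'$-invariant connection on a nonempty invariant open subset of $L\setminus F_0$. Indeed, the difference of two such connections is a tensor of type $(1,2)$. At a rational point it is fixed by a Zariski dense subgroup of $SL(n,\mathbb R)$, so it vanishes, and rational points are dense.

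Let $\Gamma_0$ be the stabilizer of $\mu_0$ in $\Gamma$. For $\gamma\in\Gamma_0$, the map $\varphi^{-1}\rho(\gamma)\varphi$ is a diffeomorphism between nonempty invariant open subsets of $L$, which are cofinite by (Be). It normalizes $\Gamma'$, so it preserves the flat connection. Lift it to $\mathbb R^n$ minus a discrete set, which is simply connected. The lift is affine, so the map extends to an affine automorphism of $L$. By the definition of $\widetilde F$, this automorphism preserves $F_0$.

The measure $\mu$ is the average of the finitely many translates of $\mu_0$. Distinct translates are $\Gamma'$-ergodic, hence mutually singular, so the corresponding translates of $U_0$ are disjoint. Take $Y=\Gamma\times_{\Gamma_0}L$ and $F=\Gamma\times_{\Gamma_0}F_0$. ∎

## 6. The punctures

**Proposition 6.1.** *In the setting of Section 5, suppose that $\varphi^*\omega$ is a constant multiple of $dx$ for a volume $\omega$ on $M$. Then $\varphi$ extends to a smooth immersion on the blow-up at each point of $\widetilde F$.*

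*Proof.* Translate the point to $0$ and pass to its stabilizer. Use the notation $(t,y)$, $u_i$, $\Lambda$ of Section 3, and scale $\omega$ so that $\varphi^*\omega=dt\,dy$.

*Step 1: the ray has a smooth endpoint.* For small $t_1$, the curve $c(t)=\varphi(t,0)$, $0<t\le t_1$, is an injective immersion. Let $p$ be an accumulation point as $t\to0$. Since $L\setminus F_0$ is embedded, $p$ is not on the curve. It is fixed by $\Lambda$ and by the $u_i$.

Take a hyperbolic $A\in\Lambda$. By continuity, the eigenvalues of $D_p\rho(A)$ are $1$ and those of $A$. So $D_p\rho(A)-I$ has rank $m$. By the implicit function theorem, the fixed points of $\rho(A)$ near $p$ lie on a smooth arc through $p$. In particular, $c$ runs monotonically along this arc whenever it is near $p$.

Start from a point $c(t)$ very close to $p$ and follow $c$ toward $p$. It can neither turn back nor reach $p$, so it continues to an end of the parameter interval. That end is not $t_1$, since $c(t_1)$ is not close to $p$. Hence $c(t)\to p$ as $t\to0$, and $c$ covers one side of the arc near $p$.

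*Step 2: the first derivative.* Along this closed half-arc, $\Lambda$ acts on the normal spaces with the character of $\mathbb R^m$. That representation is absolutely irreducible. So the intertwiners from $\mathbb R^m$ to each normal space form a line, including at $p$. These lines are the kernels of a smoothly varying finite linear system of constant rank, so they vary smoothly.

We can therefore choose coordinates $(r,w)\in\mathbb R\times\mathbb R^m$ at $p$ with three properties. The half-arc is $\{w=0,\ r\ge0\}$. Along it, each $A\in\Lambda$ has normal derivative $A$. Along it, $\omega=dr\,dw$.

Write $c(t)=(r(t),0)$. Equivariance gives $\partial_y(w\circ\varphi)(t,0)=g^{-1}I$ for a scalar function $g$. Replacing $w$ by $-w$ if necessary, we have $g>0$. Preservation of volume gives $dr/dt=g^m$. Since $Du_i-I=\partial_t\otimes dy_i$, we obtain
$$D\rho(u_i)-I=g^n\,\partial_r\otimes dw_i\qquad\text{at }(r,0),\ r>0.$$
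The left side is smooth up to $r=0$. Hence $\alpha(r)=g^n$ extends smoothly to $r=0$, and
$$t=\int_0^r\alpha(\xi)^{-m/n}\,d\xi .$$
This integral would diverge if $\alpha=O(r^2)$, because $2m/n\ge1$. There are therefore two cases.

- **Case I: $\alpha(0)>0$.** Then $t$ is a smooth coordinate on the closed half-arc, and $g$ is smooth and positive. Put $(s,\eta)=(t,y)$ and $X=\mathbb T^n$.
- **Case II: $\alpha(0)=0<\alpha'(0)$.** Substituting $\xi=\lambda r$ in the integral shows that $t$, like $g$, is $r^{1/n}$ times a smooth positive function. Then $t^n$ is a smooth coordinate on the closed half-arc, and $g/t$ is smooth and positive. Put $(s,\eta)=(t^n,y/t)$, and let $X$ be the blow-up at $0$.

In both cases $(s,\eta)$ are smooth coordinates on $X$, and $A\in\Lambda$ acts by $(s,\eta)\mapsto(s,A\eta)$. Change the target coordinates smoothly, replacing $r$ by $s(r)$, and $w$ by $gw$ or $(g/t)w$ respectively. For $s>0$, the Taylor series of $\varphi$ in $\eta$ then has the form
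$$\varphi(s,\eta)=\Big(s+\sum_{d\ge1}S_d(s,\eta),\ \ \sum_{d\ge1}W_d(s,\eta)\Big),\qquad W_1=\eta,$$
with $S_d$ and $W_d$ homogeneous of degree $d$ in $\eta$.

*Step 3: higher derivatives.* Take the degree $d$ part of $\varphi(s,A\eta)=\rho(A)\varphi(s,\eta)$. It expresses $W_d\circ A-AW_d$ in terms of the terms of lower degree. It also expresses $S_d\circ A-S_d$ in terms of those and $W_d$. These expressions are polynomials whose coefficients are derivatives of $\rho(A)$ at $(s,0)$, and so are smooth up to $s=0$.

The group $\Lambda$ is Zariski dense in $SL(m,\mathbb R)$. So it has no nonzero invariant homogeneous polynomial of degree $d\ge1$, and no nonzero equivariant homogeneous polynomial map $\mathbb R^m\to\mathbb R^m$ of degree $d\ge2$. With $A$ ranging over a finite generating set, the linear maps
$$S\mapsto(S\circ A-S)_A,\qquad W\mapsto(W\circ A-AW)_A$$
are thus injective in those degrees. They do not depend on $s$. By induction, $S_1,W_2,S_2,W_3,\dots$ all extend smoothly to $s=0$.

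*Step 4: conclusion.* Borel's lemma gives a smooth map $\psi$ near a segment $\Sigma\subset X$ with this Taylor series. Its derivative is invertible on $\Sigma$, and it has the same jets as $\varphi$ at the points of $\Sigma$ with $s>0$. By continuity, $\psi u_i$ and $\rho(u_i)\psi$ have the same jets on all of $\Sigma$. Lemma 3.4(b) gives $\varphi\sim\psi$ along $\Sigma$.

This argument applies in every primitive direction. If Case I occurred in some direction, Proposition 4.3 would make $\varphi$ a local diffeomorphism at $0$, contrary to $0\in\widetilde F$. So Case II always occurs. By Proposition 3.3, $\varphi$ is smooth on the blow-up up to the boundary. By continuity it pulls $\omega$ back to a positive density there, so it is an immersion. ∎

## 7. Proof of Theorem A

Assume that the image is infinite, and let $\omega$ be the invariant volume.

### Step 1: the ergodic components

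Apply (Z) to an ergodic component of $\omega$. If $\pi$ were trivial, there would be a measurable invariant metric, and hence a smooth one by (LM). Its isometry group is compact, of dimension at most $n(n+1)/2<n^2-1$. The image would then be finite by (M). So $\pi$ is standard or dual for almost every component.

Fix $\gamma\in\Gamma$ with an eigenvalue off the unit circle. Pesin's entropy formula holds for $\omega$, and Ruelle's inequality holds for each component. So almost every component satisfies the entropy formula, and gives $\rho(\gamma)$ positive entropy.

By (BL), these components are absolutely continuous. There are thus countably many, each a normalized restriction of $\omega$. By Theorem B, $M$ is, up to a null set, a disjoint union of open sets of the form $L\setminus F_0$. On each of them $\omega$ is a multiple of Haar measure.

### Step 2: finiteness

On the torus covering $L$, modify each form $dx_i\wedge dx_j$ by an exact form so that it vanishes near $\widetilde F$. Average under $\pm1$ if necessary. The resulting closed forms have compact support in $L\setminus F_0$, and extend by zero to $M$.

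Integration over coordinate $2$-tori avoiding $\widetilde F$ shows that these classes, taken over all pieces, are linearly independent in $H^2(M;\mathbb R)$. So there are at most $b_2(M)/\binom n2$ pieces.

The pieces therefore form an affine model $(Y,F)$. Let $X$ be its blow-up. Proposition 6.1 gives an equivariant volume-preserving immersion $\Phi:X\to M$ that is injective on the interior. Its image is compact and has full volume, so $\Phi$ is onto.

### Step 3: the gluing involution

Each point $p\in M$ has finitely many preimages. The image of a small neighbourhood of a preimage has Lebesgue density $1$ at $p$ if the preimage is interior, and density $\frac12$ if it is on the boundary. These images are disjoint up to null sets and cover a neighbourhood of $p$. So $p$ has either exactly one preimage, which is interior, or exactly two, both on the boundary.

Exchanging the two defines a fixed-point-free equivariant involution $\tau$ of $\partial X$. Its graph is closed, since $\Phi$ is locally injective, so $\tau$ is continuous. It is smooth because $\Phi\tau=\Phi$ and $\Phi|_{\partial X}$ is an immersion.

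Suppose that $\tau$ maps the boundary component over $z$ to the one over $z'$. Pass to a finite-index subgroup acting linearly at both points, and identify it with a subgroup of $SL(n,\mathbb Z)$ by its action at $z$. By (M), we may assume that its representation at $z'$ is standard or dual.

The stabilizer of a primitive vector $v$ preserves exactly one line in the standard representation, namely $\mathbb Rv$. Since $n\ge3$, it preserves no line in the dual. Equivariance of $\tau$ therefore excludes the dual.

Identify the two representations by an intertwiner, scaled to preserve volume. Then $\tau\theta=\pm\theta$ in every rational direction. By continuity this holds everywhere, with a constant sign. So $\tau$ has the form required in Section 1.

### Step 4: smoothness across the seams

The map $\Phi$ induces an equivariant homeomorphism $X/\tau\to M$. It is smooth, with invertible derivative, on each closed side of a seam. It remains to show that the two one-sided jets agree.

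In seam coordinates $(s,\theta)$, let $\Phi_+$ and $\Phi_-$ be local smooth extensions from the two sides, and put $G=\Phi_-^{-1}\Phi_+$. The jet of $G$ along the boundary component $S=\{s=0\}$ is well defined. It commutes with the action (1) of the subgroup in Step 3.

The map $G$ is the identity on $S$. Its normal derivative is positive, because the two sides have disjoint interiors. Preservation of volume makes this derivative equal to $1$.

Suppose that $G-\mathrm{id}$ has a first nonzero Taylor term in $s$, of order $k$. Let $N$ be the normal bundle of $S$. If $k=1$, this term is an invariant section of $N^*\otimes TS$. If $k\ge2$, it is an invariant section of $(N^*)^{\otimes k}\otimes TX|_S$.

Take a matrix in the subgroup with a simple dominant eigenvalue $\lambda>1$. At its attracting direction, it acts on $N$ by $\lambda^n$, and on $TS$ with eigenvalues of modulus less than $1$. All its eigenvalues on the bundles just listed therefore have modulus less than $1$, so the section vanishes at this direction. Such directions are dense, by minimality of the action on projective space. The section is thus zero, a contradiction.

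Hence the jets agree, and $X/\tau\to M$ is a smooth volume-preserving conjugacy. ∎

### Proof of Corollary C

Part 1 follows from the description of the models.

By Step 3, a boundary component can be glued to itself only if it is a sphere and the gluing is antipodal. So if every component of $Y$ is a torus, $M$ is a connected sum of tori, copies of $\mathbb{RP}^n$, and linear $S^{n-1}$-bundles over the circle. For odd $n$, a punctured $\mathbb T^n/\pm1$ is nonorientable. This proves part 3.

The components of $X$ have fundamental group $\mathbb Z^n$ or $\mathbb Z^n\rtimes\{\pm1\}$, and their boundary components are $\pi_1$-injective. By van Kampen's theorem, these groups inject into $\pi_1(M)$. If $M$ is aspherical, $\pi_1(M)$ is torsion-free and is not a nontrivial free product. The first property excludes $\mathbb T^n/\pm1$. The second then forces $Y$ to be a single torus and $F$ to be empty. This proves part 2. ∎
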